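\documentclass[12pt]{amsart}
\usepackage{mathpazo,fullpage}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cs}{cs}

\title[Moduli spaces of nonnegatively curved metrics]{Higher topology of moduli spaces of nonnegatively\\ curved metrics on simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed simply connected manifolds whose moduli spaces of metrics of nonnegative sectional curvature have infinite fundamental group and non-zero rational cohomology in any prescribed degree. In every dimension $\geq 13$ we find others for which all higher rational homotopy groups of the moduli space are non-zero. The same holds for positive Ricci curvature.
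\end{abstract}

\maketitle

\section{Introduction}

A basic fact about the moduli space of nonnegatively curved metrics on a closed manifold is that it need not be connected. By work of Kreck and Stolz~\cite{KS2} and of Dessai, Klaus and Tuschmann~\cite{DKT}, it can have infinitely many components even when the manifold is simply connected; see~\cite{TWr} for a survey. Much less is known about the topology of the individual components. The first examples with non-trivial higher rational homotopy and cohomology are due to Tuschmann and Wiemeler~\cite{TW}. They use the Cheeger--Gromoll splitting theorem to compare the moduli space with that of a flat torus, and so their closed examples have infinite fundamental group.

This leaves open whether such topology can occur for simply connected manifolds, or for positive Ricci curvature. To our knowledge no example was known in either case. There are results for positive scalar curvature~\cite{BHSW}, for Ricci-flat metrics~\cite{De}, and for the observer moduli space of Ricci positive metrics~\cite{BWW}. Higher homotopy in the \emph{space} of nonnegatively curved metrics was found in~\cite{KKRW,FR}, but those classes lie in a single orbit of the diffeomorphism group and become constant in the moduli space.

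In this paper we answer both questions. Let $\RR(M)$ be the space of Riemannian metrics on a closed manifold $M$, with the smooth topology. Call a subset $\CC\subset\RR(M)$ \emph{admissible} if it is invariant under the full diffeomorphism group and contains every metric that has both $\sec\geq 0$ and $\Ric>0$. The conditions $\sec\geq 0$, $\Ric>0$, $\Ric\geq 0$ and $\operatorname{scal}>0$ each define such a subset. We write $\M_\CC(M)=\CC/\Diff(M)$.

\begin{thm}\label{t:torus}
For every $k\geq 1$ there is a closed simply connected manifold $M$ such that for every admissible $\CC$ there are maps
$$
T^k\lra\M_\CC(M)\lra T^k
$$
whose composition has non-zero degree. In particular $\pi_1(\M_\CC(M))$ contains $\Z^k$, and $\dim H^j(\M_\CC(M);\Q)\geq\binom{k}{j}$ for all $j$.
\end{thm}

\begin{thm}\label{t:homotopy}
In every dimension $\geq 13$ there are infinitely many closed simply connected manifolds $M$ such that, for every admissible $\CC$ and a suitable base point,
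$$
\pi_j(\M_\CC(M))\otimes\Q\neq 0 \qquad \textrm{for all } j\geq 2 \ .
$$
The dimensions of these vector spaces grow at least exponentially in $j$.
\end{thm}

The proof of Theorem~\ref{t:torus} adapts the method of Kotschick~\cite{K} and of Hsiao and Kotschick~\cite{HK}. They choose generators of the rational bordism ring from families of nonnegatively curved projective bundles, on which the Milnor--Thom number is a non-constant polynomial in a twisting parameter. We choose such generators among the mapping tori of \emph{loops} of nonnegatively curved metrics. Their Pontryagin numbers then become winding numbers of Chern--Simons invariants~\cite{CS}, and algebraic independence in the bordism ring makes the loops independent in the moduli space.

Chern--Simons invariants change sign with the orientation, so we need manifolds without orientation-reversing diffeomorphisms. This complicates the construction, and our smallest example for Theorem~\ref{t:torus} has dimension $43$. For Theorem~\ref{t:homotopy} we exploit such a diffeomorphism instead. It folds the torus of metrics to $T^k/\pm 1$, which has a lot of higher homotopy.

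\section{A family of metrics on homogeneous bundles}\label{s:family}

Let $G$ be a compact connected semisimple Lie group with a bi-invariant metric, $K\subset G$ a closed subgroup, and $N$ a closed Riemannian manifold with $\sec\geq 0$ and $\Ric>0$. Fix $k\geq 0$, and suppose that we are given the following data:
\begin{itemize}
\item an isometric action $\kappa$ of $K$ on $N$, and isometric actions $\rho_i^0$ and $\rho_i^1$ of $G$ on $N$ for $1\leq i\leq k$, such that any two of these actions commute;
\item isometries $A_1,\ldots,A_k$ of $N$ such that $A_i$ commutes with $\rho_j^0$ and $\rho_j^1$ for $j\neq i$, and
\begin{equation}\label{intertwine}
A_i\,\kappa(z)\rho_i^0(z)=\kappa(z)\rho_i^1(z)\,A_i \qquad\textrm{for all } z\in K \ .
\end{equation}
\end{itemize}
Let $M=(G\times N)/K$, where $z\cdot(h,y)=(hz^{-1},\kappa(z)y)$. We construct a family of metrics on $M$ by iterating Cheeger's deformation~\cite{Ch}.

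For a set $S$ of pairs $(i,\epsilon)$ let $\rho_S$ be the product of the corresponding actions $\rho_i^\epsilon$. The \emph{$S$-action} of $G$ on $G\times N$ is
$$
b\cdot_S(h,y)=(bh,\rho_S(b)y) \ .
$$
For a covector $\alpha$ on $G\times N$, let $\mu_S(\alpha)\in\mathfrak{g}^*$ be its value on the infinitesimal generators of the $S$-action, and let $\alpha_N$ be its restriction to the tangent space of $N$. For $a\in[0,1]^k$ and $0<t<1$ set
$$
S_a(t)=\{(i,1)\mid t\leq a_i\}\cup\{(i,0)\mid t\leq 1-a_i\} \ ,
$$
and define
\begin{equation}\label{cometric}
\vert\alpha\vert_a^2=\vert\alpha_N\vert^2+\int_0^1\vert\mu_{S_a(t)}(\alpha)\vert^2\,dt \ .
\end{equation}
This quadratic form is positive definite and $K$-invariant. It is a linear combination of finitely many fixed tensors, with coefficients that are continuous in $a$. The dual metric on $G\times N$ therefore descends to a metric $g_a$ on $M$, and $a\mapsto g_a$ is a continuous map to $\RR(M)$.

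\begin{lem}\label{curvature}
Every $g_a$ has nonnegative sectional curvature and positive Ricci curvature.
\end{lem}
\begin{proof}
The set $S_a(t)$ decreases with $t$. Let $S_1\supset\dots\supset S_l$ be the values it takes on intervals of positive lengths $t_1,\ldots,t_l$, and consider the surjection
$$
\Phi\colon G^l\times N\lra G\times N \ ,\qquad \Phi(b_1,\ldots,b_l,y)=b_1\cdot_{S_1}\bigl(\cdots\bigl(b_l\cdot_{S_l}(e,y)\bigr)\cdots\bigr) \ .
$$
Give $G^l\times N$ the product metric in which the metric of the $\nu$-th copy of $G$ is divided by $t_\nu$. If $S\subset S'$, then
$$
b\cdot_{S'}(b'\cdot_S p)=(bb'b^{-1})\cdot_S(b\cdot_{S'}p) \ ,
$$
so that $\vert\mu_S\vert$ is invariant under the $S'$-action. So is $\vert\alpha_N\vert$. Hence the component of $\Phi^*\alpha$ in the $\nu$-th copy of $G$ has squared length $t_\nu\vert\mu_{S_\nu}(\alpha)\vert^2$, and its component in $N$ has length $\vert\alpha_N\vert$. This says that $\Phi$ is a Riemannian submersion onto the metric dual to~\eqref{cometric}. Dividing by $K$ we obtain a Riemannian submersion $G^l\times N\lra(M,g_a)$, and O'Neill's formula gives $\sec\geq 0$.

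For the Ricci curvature it now suffices to show that every non-zero covector of $M$ lies in a plane of positive curvature. We regard covectors of $M$ as covectors $\alpha$ on $G\times N$ that vanish on the $K$-orbits. It is enough to find a second one, $\alpha'$, such that the components of $\Phi^*\alpha$ and $\Phi^*\alpha'$ in one factor of $G^l\times N$ span a positively curved plane.

Suppose that $\alpha_N\neq 0$. Since $K$ acts freely on $G$, we can prescribe $\alpha'_N$ arbitrarily. Since $N$ has $\Ric>0$, we can use the factor $N$.

Suppose that $\alpha_N=0$. Then $\alpha$ is a left translate of some $0\neq v\in\mathfrak{k}^\perp$. If $v$ commuted with $\mathfrak{k}^\perp$, then $[v,\mathfrak{k}]\subset\mathfrak{k}^\perp$ would be orthogonal to $\mathfrak{k}^\perp$, and $v$ would be central. As $G$ is semisimple, there is thus a $v'\in\mathfrak{k}^\perp$ with $[v,v']\neq 0$. We take for $\alpha'$ its left translate and use the first copy of $G$.
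\end{proof}

By~\eqref{intertwine}, the diffeomorphism
\begin{equation}\label{Theta}
\Theta_i(h,y)=\bigl(h,\ \rho_i^1(h)\,A_i\,\rho_i^0(h)^{-1}y\bigr)
\end{equation}
of $G\times N$ commutes with $K$. We also write $\Theta_i$ for the induced diffeomorphism of $M$.

\begin{lem}\label{faces}
Suppose that $a_i=0$, $a'_i=1$, and $a_j=a'_j$ for $j\neq i$. Then $\Theta_i$ is an isometry from $g_a$ to $g_{a'}$. Consequently, for every admissible $\CC$, the metrics $g_a$ define a continuous map
$$
\iota\colon T^k=\R^k/\Z^k\lra\M_\CC(M) \ .
$$
\end{lem}
\begin{proof}
For each $t$ we have $S_a(t)=S\cup\{(i,0)\}$ and $S_{a'}(t)=S\cup\{(i,1)\}$, where $S$ involves only indices $j\neq i$. Formula~\eqref{Theta} shows that $\Theta_i$ carries the $S_a(t)$-action to the $S_{a'}(t)$-action. It also maps each slice $\{h\}\times N$ isometrically to itself. Thus it matches the two expressions~\eqref{cometric} term by term. The second claim follows using Lemma~\ref{curvature}.
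\end{proof}

In the simplest situation the family has one more symmetry.

\begin{lem}\label{fold}
Assume that $K$ and all the $\rho_i^0$ are trivial, and that $A_i=\mathrm{id}$. Then $\iota$ factors through $T^k/\pm 1$.
\end{lem}
\begin{proof}
Here we may regard $S$ as a subset of $\{1,\ldots,k\}$, with complement $S^c$, and then $S_a(t)=\{i\mid t\leq a_i\}$. Let $\rho$ be the product of all the $\rho_i^1$, and let $\psi(h,y)=(h^{-1},\rho(h)^{-1}y)$. Then
$$
\psi\bigl(b\cdot_S(h,y)\bigr)=(h^{-1}b^{-1}h)\cdot_{S^c}\psi(h,y) \ .
$$
The map $b\mapsto h^{-1}b^{-1}h$ is an isometry of $G$ fixing $e$, so $\psi$ carries $\vert\mu_S\vert$ to $\vert\mu_{S^c}\vert$. It also preserves $\vert\alpha_N\vert$. Let $\bar a=(1-a_1,\ldots,1-a_k)$. Since $S_a(t)^c=S_{\bar a}(1-t)$ for almost all $t$, the map $\psi$ is an isometry from $g_a$ to $g_{\bar a}$.
\end{proof}

\section{Pontryagin numbers of mapping tori}\label{s:numbers}

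In this section and the next we take $G=SU(3)$ and $K=\{\operatorname{diag}(z,z,z^{-2})\}\cong S^1$. The Aloff--Wallach space $B=G/K$ is a simply connected $7$-manifold. Its integral cohomology is $\Z$ in degrees $0$, $2$, $5$ and $7$, it is $\Z/3$ in degree $4$, and it vanishes otherwise. The first Chern class $x$ of the line bundle associated with the character $z$ generates $H^2(B)$, and $x^2$ generates $H^4(B)$; see~\cite{KS1}.

Let $V$ be the standard representation of $G$, and let $U$ and $U'$ be the $3$-dimensional representations of $K$ with characters $z^2+2z$ and $2z+1$. For an odd integer $r\geq 19$ and any integer $c$ consider the $r$-dimensional Hermitian vector space
$$
W_r(c)=(U\otimes\C^3)\oplus(U'\otimes\C^3)\oplus\C\oplus\C^{r-19} \ .
$$
Let $\kappa$ act through $U$ and $U'$ on the first two summands, by $z^c$ on the third, and trivially on the last. Let $\rho^0$ act as $V$ on the first $\C^3$, let $\rho^1$ act as $V^*$ on the second $\C^3$, and let both act trivially elsewhere. These three actions commute. We have
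\begin{align*}
(z^2+2z)(2z+z^{-2})+3(2z+1)&=2z^3+4z^2+6z+4+2z^{-1}\\
&=3(z^2+2z)+(2z+1)(2z^{-1}+z^2) \ ,
\end{align*}
so $\kappa\rho^0$ and $\kappa\rho^1$ are isomorphic representations of $K$. We fix a unitary map $A$ of the first two summands that satisfies~\eqref{intertwine}, and extend it by the identity.

Formula~\eqref{Theta} now defines an automorphism of the vector bundle $E=(G\times W_r(c))/K$ over $B$. It is a version of the familiar construction of odd $K$-theory classes from representations, cf.~\cite{Ho}. Its mapping torus is a vector bundle $\tilde E$ over $S^1\times B$, and we set
$$
Y_r(c)=P(\tilde E) \ .
$$
This is a closed oriented manifold of dimension $4m=2r+6$. Its Milnor--Thom number $s_m$ is the sum of the $m$-th powers of its Pontryagin roots, evaluated on the fundamental class.

\begin{prop}\label{MilnorThom}
The number $s_m(Y_r(c))$ is a polynomial of degree exactly one in $c$. In particular it vanishes for at most one value of $c$.
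\end{prop}
\begin{proof}
We work in rational cohomology, where $x^2=0$. Let $\lambda_1,\ldots,\lambda_r$ be the Chern roots of $\tilde E$, and let $\nu_j=\sum_i\lambda_i^j=j!\,\ch_j(\tilde E)$. Then $\nu_1=(18+c)x$, and $\nu_2=0$ because $H^4(S^1\times B;\Q)=0$. The classes $\nu_3$ and $\nu_4$ do not depend on $c$, since $c$ enters only through a line bundle with Chern character $1+cx$.

We claim that $\nu_3\neq 0$. Pulled back to $S^1\times G$, the bundle $\tilde E$ has the clutching function $h\mapsto\rho^1(h)A\rho^0(h)^{-1}$. The representation $V$ induces an isomorphism from $\pi_5(SU(3))$ to $\pi_5(U(r))=\Z$, and $V^*$ induces its negative. Hence the clutching function maps a generator to $\pm 6$. The resulting bundle over $S^1\times S^5$ has $\ch_3\neq 0$ by Bott periodicity, which proves the claim. Since $H^2(S^1\times B;\Q)$ is spanned by $x$, Poincar\'e duality now gives $\langle x\nu_3,[S^1\times B]\rangle\neq 0$.

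Let $\xi$ be the fiberwise hyperplane class of $P(\tilde E)$. The tangent bundle along the fibers has Pontryagin roots $(\xi+\lambda_i)^2$, and the base does not contribute to $s_m$ because $4m>8$. Thus
$$
s_m(Y_r(c))=\Bigl\langle\,\sum_i(\xi+\lambda_i)^{r+3},[Y_r(c)]\Bigr\rangle \ .
$$
Integration over the fiber sends $\xi^{r-1+j}$ to the Segre class $\sigma_j$, where
$$
\sum_j\sigma_j=c(\tilde E)^{-1}=\exp\Bigl(-\nu_1+\frac{\nu_2}{2}-\frac{\nu_3}{3}+\frac{\nu_4}{4}\Bigr) \ .
$$
As $\nu_1^2=\nu_2=0$, this means
$$
\sigma_1=-\nu_1\ ,\qquad\sigma_2=0\ ,\qquad\sigma_3=-\frac{\nu_3}{3}\ ,\qquad\sigma_4=\frac{\nu_4}{4}+\frac{\nu_1\nu_3}{3} \ .
$$
With $\nu_0=r$ we find that $s_m(Y_r(c))$ is the value on $[S^1\times B]$ of
$$
\sum_{j=0}^4\binom{r+3}{j}\nu_j\sigma_{4-j}=\left[\frac r4+\binom{r+3}{4}\right]\nu_4-\left[1+\binom{r+3}{3}\right](18+c)\,x\nu_3 \ .
$$
The coefficient of $c$ is non-zero.
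\end{proof}

Now fix $k\geq 1$. For $1\leq i\leq k$ let $r_i=13+6i$, and choose $c_i$ so that $Y_i=Y_{r_i}(c_i)$ has non-zero Milnor--Thom number. Let
$$
N=P(W_{r_1}(c_1))\times\dots\times P(W_{r_k}(c_k))
$$
with the product of the Fubini--Study metrics. Let $\kappa$ act diagonally, and let $\rho_i^0$, $\rho_i^1$ and $A_i$ act on the $i$-th factor as above. These data satisfy the assumptions of Section~\ref{s:family}. The manifold
\begin{equation}\label{M}
M=(G\times N)/K
\end{equation}
is the fiber product of $k$ projective bundles $P(E_i)$ over $B$. It is simply connected, of dimension $7+\sum_i(2r_i-2)\equiv 3\pmod 4$. Let $T(\Theta_i)$ denote the mapping torus of $\Theta_i\colon M\lra M$.

\begin{prop}\label{product}
The Pontryagin numbers of $T(\Theta_i)$ are those of $Y_i\times\prod_{j\neq i}\C P^{r_j-1}$.
\end{prop}
\begin{proof}
The mapping torus is the fiber product of the pullbacks to $Y_i$ of the $P(E_j)$ with $j\neq i$. Rationally $\ch(E_j)=r_j+c_1(E_j)$ and $c_1(E_j)^2=0$. Let $\xi_j$ be the hyperplane class of $P(E_j)$, and put $\xi'_j=\xi_j+c_1(E_j)/r_j$. The Leray--Hirsch relation becomes $(\xi'_j)^{r_j}=0$, and $(\xi'_j)^{r_j-1}$ has integral $1$ over the fiber. The $l$-th power sum of the Pontryagin roots along the fiber is
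$$
r_j\xi_j^{2l}+2l\,c_1(E_j)\,\xi_j^{2l-1}=r_j(\xi'_j)^{2l} \ .
$$
So the rational cohomology ring, the Pontryagin classes and the fundamental class agree with those of the product.
\end{proof}

The torsion in $H^4(B)$ is the reason for using this base. The next proof is a form of the classical linking form obstruction.

\begin{lem}\label{chiral}
Every diffeomorphism $f$ of the manifold~\eqref{M} preserves the orientation.
\end{lem}
\begin{proof}
By the Leray--Hirsch theorem $H^*(M)$ is a free $H^*(B)$-module on the monomials in the $\xi_j$ that form a basis of $H^*(N)$. Non-zero classes in $H^2(N)$ have non-zero squares. So the multiples of $x$ are the only classes in $H^2(M;\Z)$ whose squares are torsion, and $f^*x=\pm x$.

It follows that $f^*$ induces an automorphism of the ring $H^{\mathrm{even}}(M;\Z)/(x)=H^*(N;\Z)$. Since $N$ has signature $1$, this automorphism fixes the top class. Thus $w=\prod_j\xi_j^{r_j-1}$ satisfies $f^*w\equiv w$ modulo $x$.

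The group $H^3(M;\Z/3)=H^3(B;\Z/3)$ is generated by a class $u$ whose Bockstein is $x^2\neq 0$. Therefore $f^*u=u$. As $x^3=0$, we conclude that $f^*$ fixes $ux^2w$. By Poincar\'e duality $ux^2$ generates $H^7(B;\Z/3)$, so $ux^2w$ generates the top cohomology of $M$ modulo $3$. Hence $\deg f\equiv 1\pmod 3$, and so $\deg f=1$.
\end{proof}

\section{Bordism and Chern--Simons invariants}\label{s:bordism}

We keep the manifold $M$ of~\eqref{M}, and write $\dim M=4n-1$. Recall Thom's theorem, as presented in~\cite{MS}: rational oriented bordism classes are determined by their Pontryagin numbers, and any sequence of manifolds of dimensions $4,8,12,\ldots$ with non-zero Milnor--Thom numbers is a sequence of polynomial generators of $\Omega_*^{SO}\otimes\Q$.

\begin{prop}\label{independent}
There are integral polynomials $P_1,\ldots,P_k$ of degree $4n$ in the Pontryagin classes such that the matrix $\bigl(P_l[T(\Theta_i)]\bigr)$ has non-zero determinant.
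\end{prop}
\begin{proof}
The manifolds $Y_i$ and $\C P^{r_j-1}$ have non-zero Milnor--Thom numbers. Their dimensions $2r_i+6$ and $2r_j-2$ are pairwise distinct, because $r_j-r_i$ is a multiple of $6$ and so never equals $4$. These $2k$ manifolds are therefore part of a sequence of polynomial generators. By Proposition~\ref{product} the $T(\Theta_i)$ represent distinct monomials in these generators, so they are linearly independent.
\end{proof}

Let $P$ be an integral polynomial of degree $4n$ in the Pontryagin classes. Given two metrics $g$ and $g'$ on $M$, choose a connection $\nabla$ on the pullback of $TM$ to $[0,1]\times M$ that is pulled back from the Levi-Civita connections of $g$ and $g'$ near the two ends. The Chern--Weil integral
$$
\tau_P(g,g')=\int_{[0,1]\times M}P(\nabla)
$$
does not depend on the choice of $\nabla$, and is continuous in $g$ and $g'$; see~\cite{CS}. It satisfies $\tau_P(g,g'')=\tau_P(g,g')+\tau_P(g',g'')$.

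Suppose that $f$ is an orientation-preserving diffeomorphism and $g'=f_*g$. Then $\nabla$ descends to the tangent bundle along the fibers of the mapping torus $T(f)$, which is stably isomorphic to the tangent bundle of $T(f)$. Hence
\begin{equation}\label{winding}
\tau_P(g,f_*g)=\pm P[T(f)]\in\Z \ ,
\end{equation}
where the sign depends only on orientation conventions.

We now have everything needed for the first theorem.

\begin{proof}[Proof of Theorem~\ref{t:torus}]
Let $g_0$ be the metric $g_a$ for $a=0$, and define
$$
\cs\colon\RR(M)\lra\R^k/\Z^k \ ,\qquad \cs(g)=\bigl(\tau_{P_1}(g_0,g),\ldots,\tau_{P_k}(g_0,g)\bigr) \ .
$$
By Lemma~\ref{chiral}, formula~\eqref{winding} applies to every diffeomorphism of $M$. Together with additivity it shows that $\cs$ is $\Diff(M)$-invariant. So $\cs$ induces a continuous map $\M_\CC(M)\lra T^k$.

Let $\iota$ be the map from Lemma~\ref{faces}. The $i$-th coordinate circle of $T^k$ corresponds to a path of metrics from $g_0$ to $(\Theta_i)_*g_0$. By~\eqref{winding}, the $l$-th component of $\cs\circ\iota$ has winding number $\pm P_l[T(\Theta_i)]$ along this circle. Proposition~\ref{independent} shows that $\cs\circ\iota$ has non-zero degree. It is therefore injective on $\pi_1$ and bijective on rational cohomology, which gives the remaining claims.
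\end{proof}

\section{Higher homotopy groups}\label{s:homotopy}

Fix $k\geq 3$, $d\geq 4$, and distinct positive integers $c_1,\ldots,c_k$. Let
$$
F=(SU(2)^k\times S^d)/T^k \ ,
$$
where the maximal torus $T^k$ acts on $SU(2)^k$ from the right, and rotates the first coordinate of $S^d\subset\C\oplus\R^{d-1}$ through the character $z_1^{c_1}\cdots z_k^{c_k}$. This is the sphere bundle of $L\oplus\underline{\R}^{d-1}$ over $(S^2)^k$, where $c_1(L)=\sum_ic_ix_i$ for the standard generators $x_i$ of $H^2((S^2)^k)$. The quotient metric on $F$ has $\sec\geq 0$ and $\Ric>0$, by the case of Lemma~\ref{curvature} in which there are no actions $\rho_i^\epsilon$.

We apply Section~\ref{s:family} with $G=SU(2)$ and $N=F$. We take $K$, the $\rho_i^0$ and the $A_i$ to be trivial, and let $\rho_i^1$ be left multiplication on the $i$-th factor of $SU(2)^k$. From now on
$$
M=S^3\times F \ ,
$$
a simply connected manifold of dimension $2k+d+3$. By Lemma~\ref{fold} we have a map $\bar\iota\colon T^k/\pm 1\lra\M_\CC(M)$.

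To detect this map in all dimensions we use $\pi_3(M)$ in place of Pontryagin numbers. Let $\Lambda$ be the group of affine maps $t\mapsto\pm t+b$ of $\R^k$ with $b\in\Z^k$, so that $\R^k/\Lambda=T^k/\pm 1$.

\begin{lem}\label{action}
There is a homomorphism $\lambda\colon\Diff(M)\lra\Lambda$, constant on homotopy classes, such that $\lambda(\Theta_i)$ is the translation by the $i$-th unit vector or by its negative.
\end{lem}
\begin{proof}
The $x_i$ form a basis of $H^2(M;\Z)$. They satisfy $x_i^2=0$, and the products $x_ix_j$ with $i<j$ are linearly independent. Thus the only primitive classes of square zero are the $\pm x_i$, and a diffeomorphism $f$ permutes them. It also preserves
$$
p_1(M)=c_1(L)^2=2\sum_{i<j}c_ic_j\,x_ix_j \ .
$$
So the induced permutation of the indices preserves all products $c_ic_j$ with $i\neq j$. Since $k\geq 3$, these products determine the $c_i$, and the permutation is trivial. Hence $f_*u_i=\pm u_i$, where the $u_i$ form the basis of $\pi_2(M)$ dual to the $x_i$.

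As $d\geq 4$, the group $\pi_3(M)=\pi_3(S^3)\oplus\pi_3((S^2)^k)$ is free on the class $e_0$ of the first factor and the classes $e_i=u_i\circ\eta$, where $\eta$ is the Hopf map. We have $(-u_i)\circ\eta=u_i\circ\eta$, so $f_*$ fixes $e_1,\ldots,e_k$. Therefore $f_*e_0=\pm e_0+\sum_ib_ie_i$ with $b_i\in\Z$.

Identify $t\in\R^k$ with the line through $e_0+\sum_it_ie_i$ in $\pi_3(M)\otimes\R$. Then $f_*$ acts on these lines by $t\mapsto\pm(t+b)$, and this defines $\lambda$. Finally $\Theta_i(h,y)=(h,\rho_i^1(h)y)$, and an orbit map of $\rho_i^1$ projects to a Hopf map onto the $i$-th sphere. Thus $(\Theta_i)_*e_0=e_0\pm e_i$.
\end{proof}

The next lemma provides a substitute for the Chern--Simons invariants.

\begin{lem}\label{equivariant}
There is a continuous map $\Psi\colon\RR(M)\lra\R^k$ with $\Psi(f_*g)=\lambda(f)\Psi(g)$ for all $f\in\Diff(M)$.
\end{lem}
\begin{proof}
Let $\delta(g,g')$ be the least $s\geq 0$ with $e^{-s}g\leq g'\leq e^sg$. This is a continuous $\Diff(M)$-invariant distance on $\RR(M)$. Fix a metric $g_0$, and for $\gamma$ in the image of $\lambda$ put
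$$
D_\gamma(g)=\inf\{\delta(f_*g_0,g)\mid\lambda(f)=\gamma\} \ .
$$
Each $D_\gamma$ is $1$-Lipschitz for $\delta$, and $D_{\lambda(f)\gamma}(f_*g)=D_\gamma(g)$.

For given $g$ and $C$, the diffeomorphisms $f$ with $\delta(f_*g_0,g)<C$ are uniformly Lipschitz. By the Arzel\`a--Ascoli theorem they lie in finitely many homotopy classes. So $D_\gamma(g)<C$ for only finitely many $\gamma$. It follows that $D=\min_\gamma D_\gamma$ is a well-defined invariant $1$-Lipschitz function, and that the continuous functions
$$
w_\gamma=\max\{0,\,1+D-D_\gamma\}
$$
form a locally finite family with sum at least $1$. Since $\Lambda$ acts by affine maps, the weighted average
$$
\Psi(g)=\sum_\gamma w_\gamma(g)\,\gamma(0)\Big/\sum_\gamma w_\gamma(g)
$$
is equivariant.
\end{proof}

\begin{prop}\label{retract}
The map $\bar\iota\colon T^k/\pm 1\lra\M_\CC(M)$ is injective on rational homology, and on $\pi_j\otimes\Q$ for all $j\geq 2$.
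\end{prop}
\begin{proof}
Write $Z=T^k/\pm 1$, with projection $q\colon T^k\lra Z$. The map $\Psi$ descends to a map $\bar\Psi\colon\M_\CC(M)\lra Z$. By Lemmas~\ref{faces} and~\ref{action}, moving $a$ from the face $a_i=0$ to the face $a_i=1$ changes $\Psi(g_a)$ by plus or minus the $i$-th unit vector. So $a\mapsto\Psi(g_a)$ induces a homotopy equivalence $\phi$ of $T^k$, and
$$
(\bar\Psi\circ\bar\iota)\circ q=q\circ\phi \ .
$$
Now $q^*$ identifies $H^*(Z;\Q)$ with the invariant subring $H^{\mathrm{even}}(T^k;\Q)$. It follows that $\bar\Psi\circ\bar\iota$ is injective, and hence bijective, on $H^*(Z;\Q)$.

The group $\Lambda$ is generated by elements with fixed points, so $Z$ is simply connected by Armstrong's theorem~\cite{A}. The rational Whitehead theorem shows that $\bar\Psi\circ\bar\iota$ is bijective on the rational homotopy groups as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:homotopy}]
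Take $k=3$, so that $\dim M=d+9$ can be any integer $\geq 13$. The space $T^3/\pm 1$ is simply connected, and its reduced rational homology is $\Q^3$, concentrated in degree $2$. By the Hurewicz theorem there is a rational homotopy equivalence
$$
S^2\vee S^2\vee S^2\lra T^3/\pm 1 \ .
$$
By Hilton's theorem~\cite{Hi}, the group $\pi_j$ of this wedge has an infinite cyclic summand for each basic product of weight $j-1$ on three letters. The number of these products is positive for all $j\geq 2$, and is asymptotic to $3^{j-1}/(j-1)$. By Proposition~\ref{retract} it is a lower bound for the dimension of $\pi_j(\M_\CC(M))\otimes\Q$, based at the product metric on $S^3\times F$.

Finally, multiplying all the $c_i$ by a common factor makes the divisibility of the non-zero class $p_1(M)$ arbitrarily large. So we obtain infinitely many diffeomorphism types in each dimension.
\end{proof}

\begin{rem}
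For general $k\geq 3$, Proposition~\ref{retract} gives simply connected manifolds of every dimension $\geq 2k+7$ with $\dim H^{2j}(\M_\CC(M);\Q)\geq\binom{k}{2j}$ for all $j$.
\end{rem}

\end{document}
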